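# Conforming Delaunay meshes of polynomial size in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $n$ simplices in $\mathbb R^d$ can be resolved by a Delaunay mesh with at most $Cn^C$ elements, where $C$ depends only on $d$. No distance or angle of the input enters the bound. A polynomial bound was known in the plane, whereas the size of the known three-dimensional constructions depends on the geometry. Our meshes are anisotropic, and their circumradii can be made at most $h$ at a cost that is optimal in $h$. They support a monotone discretization of diffusion problems whose error constant is unaffected by thin layers and small angles.

## 1 Introduction

A mesh for a partial differential equation has to resolve the boundary and the material interfaces, satisfy the hypotheses of the error analysis, and have few elements. Under shape regularity these demands conflict: a unit plate of thickness $t$ in $\mathbb R^d$ needs at least a constant times $t^{1-d}$ elements.

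Anisotropic error estimates allow thin elements. Babuška and Aziz [1] used the maximum-angle condition, and Kobayashi and Tsuchiya [12] bounded the error on a triangle by its circumradius. Ishizaka, Kobayashi and Tsuchiya [11] introduced a parameter $H_T$ for triangles and tetrahedra that is comparable to the circumradius in the plane. For Delaunay meshes that conform to the domain, the finite volume scheme on the dual Voronoi cells satisfies a maximum principle and an error estimate without shape regularity [9, 14]. In all these estimates the mesh is given in advance.

It is therefore natural to ask whether anisotropic elements can free the size of such a mesh from the geometry of the domain. This is the conforming Delaunay problem; see [2, 5]. For a planar straight-line graph of size $n$, Edelsbrunner and Tan [8] proved that $O(n^3)$ vertices suffice, and Bishop [3] improved this to $O(n^{2.5})$. In three dimensions, conforming Delaunay meshes were constructed by Murphy, Mount and Gable [13], by Cohen-Steiner, Colin de Verdière and Yvinec [7], and by Cheng and Poon [6]. Their sizes depend on the distances and angles between input faces. To our knowledge, no bound in terms of $n$ alone, polynomial or otherwise, was known for $d\ge3$.

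This paper proves a polynomial bound in every dimension. We show that for any $n$ hyperplanes there are polynomially many points such that the Voronoi cell of each point meets only the hyperplanes through that point. Every Delaunay mesh of these points conforms to the hyperplanes. It also has the Gabriel property and the location of circumcentres required for finite volumes.

As in [7, 13], we treat the input in order of increasing dimension. The first step uses graded nets similar to those in approximate Voronoi diagrams [10]. The induction has two new ingredients. One is a condition stating that the input looks nearly the same, up to scaling, from a point and from its nearest site. The other is a placement of sites along a spanning tree, by which a single cross-section serves a bundle of almost parallel flats over an arbitrarily long distance.

Section 2 reduces the problem to a property of Voronoi cells. Section 3 defines adapted point sets and proves three lemmas about them. Section 4 carries out the induction. Section 5 gives the meshes and the error estimate. The main results are Theorems 2 and 3.

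## 2 Preliminaries

### 2.1 Flats and Voronoi Cells

Let $d\ge2$. The constants $C$ and $c$, and those in $O(\cdot)$, depend only on $d$. A number is *small* if it is positive and less than a suitable $c$.

A *flat* is an affine subspace of $\mathbb R^d$. For a flat $A$, let $\pi_A$ be the orthogonal projection onto $A$, let $A^\perp$ be its normal space, and set
$$n_A(x):=x-\pi_A(x).$$
If $B\subset A$, then $n_A(x)$ is the orthogonal projection of $n_B(x)$ onto $A^\perp$.

Let $P$ be a nonempty set of points, called *sites*. We assume that $P$ is finite, or locally finite with $\operatorname{dist}(\cdot,P)$ bounded. Let $\mathcal N_P(x)$ be the set of sites nearest to $x$. The Voronoi cell $V_p:=\{x: p\in\mathcal N_P(x)\}$ is closed and convex. The polytopes $\operatorname{conv}\mathcal N_P(x)$ form the Delaunay subdivision of $\operatorname{conv}P$. A *Delaunay mesh* is any triangulation of this subdivision without new vertices.

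### 2.2 Protected Hyperplanes

A finite family $\mathcal H$ of hyperplanes partitions $\mathbb R^d$ into relatively open convex *faces*.

**Definition 1.** The set $P$ *protects* $\mathcal H$ if $\mathcal N_P(x)\subset H$ whenever $x\in H\in\mathcal H$.

**Lemma 1.** *Let $P$ protect $\mathcal H$, and take any Delaunay mesh of $P$.*

1. *If $x$ lies in a face $\Gamma$, then $\mathcal N_P(x)\subset\overline\Gamma$.*
2. *The closure of every bounded face is a union of simplices of the mesh.*
3. *Let a $k$-simplex $T$ of the mesh lie in the closure of a $k$-dimensional face $\Gamma$. Then its circumcentre lies in $\Gamma$. The open $d$-dimensional ball with the circumcentre and circumradius of $T$ contains no site (the Gabriel property).*

*Proof.* Let $p\in\mathcal N_P(x)$. If $H\in\mathcal H$ strictly separated $p$ from $x$, the segment $[p,x]\subset V_p$ would meet $H$, forcing $p\in H$. Together with Definition 1, this proves 1.

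In particular, every zero-dimensional face is a site, so the bounded faces lie in $\operatorname{conv}P$. By 1, each simplex lies in a closed face, so its relative interior lies in a single face. This proves 2.

Let $z\in\operatorname{aff}T$ be the circumcentre of $T$. Since $T$ is Delaunay, no site in $\operatorname{aff}T$ is closer to $z$ than the vertices of $T$. By protection, $\mathcal N_P(z)\subset\operatorname{aff}T$. Hence the vertices of $T$ belong to $\mathcal N_P(z)$. The face containing $z$ lies in $\operatorname{aff}T$ and, by 1, has $T$ in its closure. It is therefore $\Gamma$. ∎

## 3 Adapted Point Sets

This section introduces a quantitative form of protection that can be carried through an induction on dimension.

### 3.1 Admissible Points

**Definition 2.** Let $\mathcal A$ be a finite family of flats. A point $p$ is *$(\varepsilon,\Theta)$-admissible* for $x$ with respect to $\mathcal A$ if, for every map $\Lambda=(n_A,n_{A'})$ with $A,A'\in\mathcal A$, there is $\theta\in[0,\Theta]$ such that
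$$|\Lambda(p)-\theta\Lambda(x)|\le\varepsilon\theta|\Lambda(x)|. \tag{3.1}$$
The case $A=A'$ is included, and $\theta$ may depend on the pair. A finite set $P$ is *$(\varepsilon,\Theta)$-adapted* to $\mathcal A$ if, for every $x\in\mathbb R^d$, all points of $\mathcal N_P(x)$ are admissible for $x$.

We use three immediate consequences.

- A set adapted to a family of hyperplanes protects it.
- The points admissible for a fixed $x$ form a convex set, as one sees by averaging the values of $\theta$.
- For small $\varepsilon$, the right side of (3.1) may be replaced by $\varepsilon|\Lambda(p)|$, and conversely, at the cost of doubling $\varepsilon$.

Let $\mathcal B$ be a family of flats and $B\in\mathcal B$. We say that a flat $A$ is *represented at $B$* if some $B'\in\mathcal B$ satisfies $\pi_A(B)\subset B'\subset A$. Every member of $\mathcal B$ is represented at $B$.

**Lemma 2.** *Let $p$ be $(\eta,\Theta)$-admissible for $z$ with respect to $\mathcal B$, with $\eta$ small. Let $A,A'$ be represented at $B\in\mathcal B$, and let $\Lambda=(n_A,n_{A'})$. Then, for some $\theta\in[0,\Theta]$,*
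$$|\Lambda(p)-\theta\Lambda(z)|+|n_B(p)-\theta n_B(z)|\le C\eta\big(|\Lambda(p)|+|n_B(p)|\big).$$

*Proof.* Let $B_1,B_2,B_3$ be $B$ and the two representing flats. Put $u_i=n_{B_i}(p)$ and $v_i=n_{B_i}(z)$, numbered so that $|v_1|$ is largest. If $v_1=0$, all $u_i$ vanish and we take $\theta=0$.

Otherwise let $\theta,\theta'$ be the numbers in (3.1) for $(B_1,B_2)$ and $(B_1,B_3)$. Comparing the first components gives $|\theta-\theta'|\le C\eta\theta$. Hence
$$|u_i-\theta v_i|\le C\eta\theta|v_1|\le C\eta|u_1|,\qquad i=1,2,3.$$
If $B_i$ represents $A$, it contains $\pi_A\pi_B(p)$, so $|u_i|\le|n_A(p)|+|n_B(p)|$. The same holds for $A'$. Projecting onto $A^\perp$ and $A'^\perp$ completes the proof. ∎

### 3.2 Rotation of a Site

The next lemma shows that a site rotated about a flat remains nearly admissible wherever it competes with the original sites.

**Lemma 3.** *Let $P_0$ be $(\eta,\Theta)$-adapted to $\mathcal B$, where $\eta\le\sigma^2$ and $\sigma$ is small. Let $B\in\mathcal B$ have codimension at least two. Let $p\in P_0$ and $\hat p\in\mathbb R^d$ satisfy*
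$$\pi_B(\hat p)=\pi_B(p),\qquad |n_B(\hat p)|=|n_B(p)|=:\varrho>0 .$$
*Suppose that $x\notin B$ and*
$$|x-\hat p|^2\le\operatorname{dist}(x,P_0)^2+\sigma^2\varrho\,|n_B(x)|. \tag{3.2}$$
*If $A,A'$ are represented at $B$ and $\Lambda=(n_A,n_{A'})$, then, for some $\theta\in[0,\Theta]$,*
$$|\Lambda(\hat p)-\theta\Lambda(x)|\le C\big(\sigma\varrho+\eta|\Lambda(\hat p)|\big).$$

*Proof.* The function $G(z):=|z-p|^2-\operatorname{dist}(z,P_0)^2$ is nonnegative, convex and piecewise affine. Its subdifferential is $2(\operatorname{conv}\mathcal N_{P_0}(z)-p)$. For $\nu\in B^\perp$, set
$$g(\nu):=G(\pi_B(x)+\nu)+2\nu\cdot n_B(p).$$
The affine pieces of $g$ active at $\nu$ have gradients $2n_B(p')$, where $p'$ is a site nearest to $\pi_B(x)+\nu$. By (3.1), $g$ is nondecreasing along every curve with $\nu\cdot\dot\nu\ge\eta|\nu||\dot\nu|$.

Let $\mu:=|n_B(x)|/\varrho$ and $\mu':=e^{-2\pi\eta}\mu$. A logarithmic spiral of this kind leads from $\mu'n_B(p)$ to $n_B(x)$. With (3.2), this gives
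$$g(\mu'n_B(p))\le g(n_B(x))\le\sigma^2\mu\varrho^2+2n_B(x)\cdot n_B(\hat p).$$
The last term equals $2\mu\varrho^2-\mu^{-1}|n_B(x)-\mu n_B(\hat p)|^2$. Thus $x':=\pi_B(x)+\mu'n_B(p)$ satisfies
$$G(x')+\mu^{-1}|n_B(x)-\mu n_B(\hat p)|^2\le C\sigma^2\mu\varrho^2. \tag{3.3}$$

We now find a small subgradient near $x'$, in the manner of [4]. Let $z$ minimize $G(z)+\mu^{-1}|z-x'|^2$ over $\mathbb R^d$. Then $|z-x'|\le C\sigma\mu\varrho$, and
$$\bar p:=p+(x'-z)/\mu\in\operatorname{conv}\mathcal N_{P_0}(z).$$
Hence $\bar p$ is admissible for $z$, and $|\bar p-p|\le C\sigma\varrho$. By (3.3),
$$x-z=\mu(\hat p-\bar p)+O(\sigma\mu\varrho),\qquad n_B(z)=\mu n_B(\bar p)+O(\sigma\mu\varrho). \tag{3.4}$$

Take $\theta$ from Lemma 2 for $\bar p$ and $z$. Since $|\hat p-\bar p|\le3\varrho$, the error in that lemma is at most $e:=C\eta(|\Lambda(\hat p)|+\varrho)$. The second relation in (3.4) gives $|1-\theta\mu|\varrho\le C(e+\sigma\varrho)$. The first then gives
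$$|(\hat p-\bar p)-\theta(x-z)|\le C(e+\sigma\varrho).$$
Apply the linear part of $\Lambda$ and add $\Lambda(\bar p)-\theta\Lambda(z)$. ∎

### 3.3 Nets around Finitely Many Points

**Lemma 4.** *Let $Y\subset\mathbb R^k$, $1\le k\le d$, consist of $N\ge1$ points, called centres. Let $\varepsilon$ be small and $L:=\varepsilon^{-3}$. There is a set $Z\supset Y$ of at most $C(N/\varepsilon)^C$ points with the following properties.*

*(a) Each $q\in Z\setminus Y$ has an owner $i\in Y$ and a witness $l\in Y\setminus\{i\}$ such that*
$$L^{-1}\le\frac{|q-i|}{|l-i|}\le L,\qquad |q-i|\le2L|q-q'|\quad\text{for all }q'\in Z\setminus\{q\}.$$

*(b) Let $q\in Z$, $c_1,c_2\in Y$ and $D:=\max_\nu|q-c_\nu|>0$. Suppose that $y\in\mathbb R^k$ satisfies*
$$|y-q'|^2\ge|y-q|^2-\varepsilon^6D\,(D+|y-q|) \tag{3.5}$$
*for all $q'\in Z$ with $|q'-q|\le3D$. Then there is $\theta\in[0,3]$ such that*
$$|q-c_\nu-\theta(y-c_\nu)|\le C\varepsilon D,\qquad\nu=1,2.$$

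*Proof.* Let $\omega:=\operatorname{dist}(\cdot,Y)$. A radius $t$ is *active* at a centre $i$ if $L^{-1}\le t/|l-i|\le L$ for some other centre $l$. A point $q$ is a *candidate* if, for some centre $i$, the radius $t=|q-i|$ is active at $i$ and $\omega(q)\ge t/2$.

Let $Z$ consist of $Y$ and a maximal set of candidates satisfying
$$|q-q'|\ge\max\{\omega(q),\omega(q')\}/L\qquad(q\ne q').$$
By a volume count, each pair $(i,l)$ contributes at most $CL^{3k}$ points. Property (a) is immediate. By maximality, every candidate $w$ is within $2\omega(w)/L$ of $Z$.

For (b), we first note that the following condition is sufficient.

(∗) For some $R\in[\varepsilon^2D/10,\varepsilon D]$, every point at distance $R$ from $q$ is within $3R/4$ of $Z$.

Indeed, if $y\ne q$, condition (∗) provides $q'\in Z$ with $|q'-q|\le2R$ and $(q'-q)\cdot(y-q)\ge R|y-q|/4$. Then (3.5) gives $|y-q|\le CR$, and we take $\theta=1$.

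Let $i$ be the owner of $q$, with $i=q$ if $q\in Y$. Put $t:=|q-i|\le2D$.

*Case 1: $t\le\varepsilon^2D$.* Take $R=\varepsilon D$. Some centre has distance between $D/2$ and $2D$ from $i$. Hence, if $|w-q|=R$, the radius $|w-i|$ is active at $i$. Either $w$ is a candidate or $\omega(w)<|w-i|/2\le3R/4$. Thus (∗) holds.

*Case 2: $t>\varepsilon^2D$, and some centre $l$ satisfies $2t/L\le|l-i|\le Lt/2$.* Take $R=\varepsilon^2D/10$ and $|w-q|=R$. The radius $|w-i|$ is active at $i$, and $\omega(w)\ge2t/5$. If $\omega(w)\ge|w-i|/2$, then $w$ is a candidate. Otherwise $\omega(w)$ is active at the centre nearest to $w$, with witness $i$, and again $w$ is a candidate. Since $2\omega(w)/L\le C\varepsilon^3D$, condition (∗) holds.

*Case 3: $t>\varepsilon^2D$, and there is no such centre.* Translate $i$ to the origin. We have $|c_\nu|\le3D<Lt/2$, so $|c_\nu|<2t/L$ and $D=t(1+O(\varepsilon^3))$. Every point of the sphere $|w|=t$ is a candidate. Using $q'=0$ in (3.5) gives $|y|\ge t/3$. Using a point $q'$ within $2t/L$ of $ty/|y|$ gives
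$$y\cdot q\ge(1-C\varepsilon^3)\,t|y|.$$
The assertion follows with $\theta=t/|y|$. ∎

## 4 Construction of Adapted Point Sets

This section passes from flats of dimension $j-1$ to flats of dimension $j$, where $1\le j\le d-1$. We start from a set $P_0$ adapted to auxiliary flats of dimension $j-1$. Each $p\in P_0$ is then enlarged to a small cross-section $S_p$ of the nearby $j$-flats.

Fix a family $\mathcal A$ of $N\ge1$ distinct $j$-flats and a small $\varepsilon$. Put $\Theta:=3\cdot12^{j-1}$.

The letter $K$ denotes a quantity bounded by $C(N/\varepsilon)^C$. It may change from line to line, but it never depends on the parameter $\delta$ below. Only finitely many such quantities occur. We can therefore fix $\delta=c(\varepsilon/N)^C$ so small that $K\delta^{1/3}\le1$ for all of them.

### 4.1 Auxiliary Flats

For each $F\in\mathcal A$, fix orthonormal coordinates in $F^\perp$, and write points as $(b,y)\in F\times F^\perp$. Call $A\in\mathcal A$ a *graph* over $F$ if $\pi_A$ and $\pi_F$ identify the two flats, that is, if $\pi_F(A)=F$. In that case $A=\{(b,y_A(b))\}$ with $y_A$ affine. In particular, $y_F=0$. Let $\mathcal U_F$ be the set of all coordinates of the maps $y_A-y_{A'}$.

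The family $\mathcal L^1_F$ consists of the following affine functions on $F$:

- $v-\kappa u$, for $u,v\in\mathcal U_F$ and $\kappa\in\delta^2\mathbb Z\cap[-2,2]$;
- for each $A$ that is not a graph, one nonconstant function vanishing on $\pi_F(A)$;
- one further, arbitrary, nonconstant function.

The family $\mathcal L^2_F$ consists of the functions $v-\kappa\ell/|\nabla\ell|$, where $v\in\mathcal U_F$, the function $\ell\in\mathcal L^1_F$ is nonconstant, and $\kappa\in\delta^5\mathbb Z\cap[-1,1]$.

Let $\mathcal B$ contain the zero sets of all nonconstant functions in these families, for all $F$. For each such zero set $B$ and each $A\in\mathcal A$, also include one hyperplane of $A$ containing $\pi_A(B)$. All members of $\mathcal B$ have dimension $j-1$, and their number is polynomial in $N/\varepsilon$. Every $A\in\mathcal A$ is represented at each of the zero sets.

Assume that $P_0$ is $(\delta^7,\Theta)$-adapted to $\mathcal B$.

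### 4.2 Coordinates at a Site

Fix $p\in P_0$. Let $F$ be a flat of $\mathcal A$ nearest to $p$. Move the origin to $\pi_F(p)$, so that $p=(0,y_p)$. Among the zero sets of nonconstant functions in $\mathcal L_F^1$, let $B$ be nearest to the origin. Set
$$\rho:=\operatorname{dist}(0,B),\qquad r:=\delta^3\rho,\qquad r_0:=\frac r{100N}.$$

If $|y_p|\ge r_0$, we put $S_p:=\{p\}$. For any $\Lambda=(n_A,n_{A'})$ with $A,A'\in\mathcal A$, we then have
$$|n_B(p)|\le\rho+|y_p|\le K\delta^{-3}|\Lambda(p)|.$$
By Lemma 2, $p$ is $(\varepsilon,\Theta)$-admissible with respect to $\mathcal A$ for every $x$ with $p\in\mathcal N_{P_0}(x)$.

From now on assume that $|y_p|<r_0$, so that $\rho>0$. A function in $\mathcal L^1_F$ is either identically zero or has no zero in $|b|<\rho$. Hence
$$|\nabla\ell|\le|\ell(0)|/\rho\qquad(\ell\in\mathcal L_F^1). \tag{4.1}$$

Let $\mathcal L$ consist of the functions in $\mathcal L^1_F\cup\mathcal L^2_F$ with no zero in $|b|\le\delta^2\rho/4$. Define
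$$\Delta:=\Big\{b\in F:\ \frac{\ell(b)}{\ell(0)}\ge\frac1{4\Theta}\ \text{ for all }\ell\in\mathcal L\Big\}.$$
This set may be unbounded. A *factor* is an affine function $\mu$ on $F$ such that
$$\mu(0)=1,\qquad|\nabla\mu|\le1/\rho,\qquad\mu\ge1/(4\Theta)\ \text{ on }\Delta.$$
Convex combinations of factors are factors. Let $\mu_*$ be the factor vanishing on $B$.

We abbreviate $y_A(0)$ to $y_A$. By (4.1), distinct graphs have distinct points $y_A$. By the pigeonhole principle, there is $R_*\in[r_0,r/2]$ such that
$$\text{no graph satisfies }R_*<|y_A|\le R_*+10r_0. \tag{4.2}$$
The *centres* are $y_p$ and the points $y_A$ with $|y_A|\le R_*$. Apply Lemma 4 to them in $F^\perp$. Let $Z$ consist of the resulting points of norm at most $R_*+8r_0$. Thus $Z$ contains all centres, lies in $|y|\le r$, and has at most $K$ points. We denote its points by $y_q$ and also write $q\in Z$.

### 4.3 Tracks

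We pass a $j$-flat through each point of $Z$ so that the sections of these flats are nearly homothetic over all of $\Delta$.

**Lemma 5.** *There are affine maps $y_q(b)=y_q+M_qb$, $q\in Z$, called tracks, which agree with $y_A(b)$ for the centres $y_A$ and have the following properties.*

1. *$\|M_q-M_{q'}\|\le K|y_q-y_{q'}|/\rho$. In particular, $\|M_q\|\le K\delta^3$.*
2. *Every $E\subset Z$ with at least two points has a factor $\mu_E$ such that, for $q,q'\in E$ and $b\in\Delta$,*
$$|y_q(b)-y_{q'}(b)-\mu_E(b)(y_q-y_{q'})|\le K\delta\,\mu_E(b)\operatorname{diam}E. \tag{4.3}$$
3. *For $q\in Z$ and $b\in\Delta$,*
$$|y_q(b)-\mu_*(b)y_q|\le K\delta\,\mu_*(b)\,r. \tag{4.4}$$

*Proof.* All inequalities between factors are understood on $\Delta$.

*Step 1: the centres $y_A$.* Property 1 follows from (4.1). Given $E$, choose a coordinate $u$ of a difference of two of its tracks with $|u(0)|$ maximal. Put $\mu_E:=u/u(0)$. For any other such coordinate $v$, choose $\kappa^\pm\in\delta^2\mathbb Z$ with
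$$\kappa^-<v(0)/u(0)<\kappa^+,\qquad\kappa^+-\kappa^-\le2\delta^2.$$
The functions $v-\kappa^\pm u$ keep their signs on $\Delta$. Hence $|v(b)-\mu_E(b)v(0)|\le2\delta^2\mu_E(b)|u(0)|$. This is (4.3), with $C\delta^2$ in place of $K\delta$.

Next let $v$ be a coordinate of $y_A(\cdot)$. Choose $\kappa^\pm\in\delta^5\mathbb Z$ such that
$$\delta^2r\le\pm(\kappa^\pm\rho-v(0))\le2\delta^2r.$$
The functions $v-\kappa^\pm\rho\mu_*$ belong to $\mathcal L_F^2$ and have gradients of norm at most $3\delta^3$. Their zeros are therefore at distance at least $\delta^2\rho/3$ from the origin, so they keep their signs on $\Delta$. This proves (4.4), again with $C\delta^2$.

For $E'\subset E$, apply these estimates to a pair of points realizing $\operatorname{diam}E'$. We obtain
$$\begin{aligned}
|\mu_{E'}-\mu_E|\operatorname{diam}E'&\le C\delta^2\mu_E\operatorname{diam}E,\\
|\mu_{E'}-\mu_*|\operatorname{diam}E'&\le C\delta^2\mu_*r.
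\end{aligned} \tag{4.5}$$

*Step 2: the centre $y_p$.* If $y_p=0$, it is already a centre from Step 1. Let $t:=|y_p|>0$. By the choice of $F$, we have $|y_p-y_A|\ge t$ for every graph $A$.

Call the pairs $(|y_A|,\mu_{\{0,y_A\}})$, for nonzero centres $y_A$, and the pair $(r,\mu_*)$ *scales*. By (4.5), two scales with $t'\le t''$ satisfy
$$|\mu'-\mu''|\,t'\le C\delta^2\mu''t''. \tag{4.6}$$
Let $(t_2,\mu_2)$ be a smallest scale with $t_2\ge t$, and $(t_1,\mu_1)$ a largest scale with $t_1<t$. Define
$$\lambda:=\min\Big\{1,\frac{t_1}{\delta t}\Big\},\qquad\mu_p:=\lambda\mu_1+(1-\lambda)\mu_2,\qquad y_p(b):=\mu_p(b)y_p.$$
If there is no scale below $t$, take $\mu_p:=\mu_2$ instead. Otherwise we have
$$|\mu_p-\mu_2|\,t\le\delta^{-1}|\mu_1-\mu_2|\,t_1\le C\delta\mu_2t_2,\qquad|\mu_p-\mu_1|\,t_1\le2\delta\mu_pt.$$
The second inequality is trivial if $\lambda=1$, and otherwise follows from $t_1=\delta\lambda t$. Thus (4.6) remains true, with $\delta$ in place of $\delta^2$, after the scale $(t,\mu_p)$ is added. This gives (4.4) for $p$.

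Let a set $E$ of at least two centres contain $y_p$. Then $\operatorname{diam}E\ge t$, so all its points have norm at most $2\operatorname{diam}E$. Take for $\mu_E$ the factor in the scale of a point of $E$ of largest norm. The extended form of (4.6) gives (4.3) with $C\delta$. Property 1 follows from
$$\|M_p-M_A\|\le C(t+|y_A|)/\rho\le C|y_p-y_A|/\rho .$$
Consequently (4.5) holds for all centres, with $\delta$ in place of $\delta^2$.

*Step 3: the remaining points.* If $q$ has owner $i$ and witness $l$, set
$$y_q(b):=y_i(b)+\mu_{\{i,l\}}(b)(y_q-y_i).$$
Property 1 follows from Lemma 4(a).

Given $E$, let $\widehat E$ consist of the centres in $E$ and the owners and witnesses of its other points. Lemma 4(a) gives $\operatorname{diam}\widehat E\le K\operatorname{diam}E$. With (4.5), it also gives
$$|\mu_{\{i,l\}}-\mu_{\widehat E}|\,|y_q-y_i|\le K\delta\,\mu_{\widehat E}\operatorname{diam}E.$$
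Hence (4.3) holds with $\mu_E:=\mu_{\widehat E}$. The second line of (4.5) gives (4.4) in the same way. ∎

### 4.4 Placement of the New Sites

Write $x_q(b):=(b,y_q(b))$, and let $J_q$ be the linear part of this map. We choose one site $a_q=x_q(s_q)$ on each track.

Take a Euclidean minimum spanning tree of $Z$, rooted at $y_p$. Every edge on its path from $q$ to $q'$ has length at most $|y_q-y_{q'}|$, since otherwise an exchange would shorten the tree. Put $s_p:=0$, so that $a_p=p$. Along each edge $qq'$ directed away from the root, determine $s_{q'}$ by
$$(J_q+J_{q'})^T(a_{q'}-a_q)=0. \tag{4.7}$$
Thus the step is orthogonal to the mean direction of the two tracks. For $s:=s_{q'}-s_q$, the equation reads
$$\big(2I+(M_q+M_{q'})^TM_{q'}\big)s=-(M_q+M_{q'})^T\big(y_{q'}(s_q)-y_q(s_q)\big).$$
By Lemma 5(1), it has a unique solution. As long as $|s_q|\le r$, this solution satisfies $|s|\le K\delta^3|y_{q'}-y_q|$. Summing over at most $|Z|$ edges shows inductively that $|s_q|\le K\delta^3r\le r$ for all $q$.

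The same bounds, summed along tree paths, give
$$|a_{q'}-a_q-(0,y_{q'}-y_q)|\le K\delta^3|y_{q'}-y_q|\qquad(q,q'\in Z). \tag{4.8}$$
We set $S_p:=\{a_q:q\in Z\}$.

The next lemma compares distances to these sites. Its error does not involve $|b|$, which is why the length of a Voronoi cell does not affect our bound.

**Lemma 6.** *Let $x=(b,y)$, $D>0$ and $\mu\ge1/(4\Theta)$. Suppose that every $k$ on the tree path from $q$ to $q'$ satisfies*
$$|y_k-y_q|\le KD,\qquad|y_k(b)-y_q(b)-\mu(y_k-y_q)|\le K\delta\mu D .$$
*Let $v$ be the $F^\perp$-component of $a_{q'}-a_q$. Then*
$$|x-a_{q'}|^2-|x-a_q|^2=\mu|v|^2-2(y-y_q(b))\cdot v+O(K\delta\mu D^2).$$

*Proof.* Put $w_k:=x_k(b)-a_k=J_k(b-s_k)$ and
$$W(k,l):=(w_k+w_l)\cdot(a_l-a_k).$$
Expanding the squares gives
$$|x-a_{q'}|^2-|x-a_q|^2=(y_q(b)+y_{q'}(b)-2y)\cdot v-W(q,q').$$
By the hypothesis and (4.8), it suffices to prove $|W(q,q')|\le K\delta\mu D^2$.

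For an edge $kl$ of the path,
$$w_k+w_l=(J_k+J_l)\Big(b-\frac{s_k+s_l}2\Big)+\frac12(J_k-J_l)(s_l-s_k).$$
The first term is orthogonal to $a_l-a_k$ by (4.7). Hence $|W(k,l)|\le K\delta D^2$.

Now sum $W$ around the closed polygon formed by the path and the step from $q'$ back to $q$. The hypothesis and (4.8) give
$$w_k=w_q+(\mu-1)(a_k-a_q)+O(K\delta\mu D).$$
The contributions of the first two terms telescope to zero. The sum is therefore $O(K\delta\mu D^2)$. Subtracting the tree edges proves the assertion. ∎

### 4.5 Admissibility of the New Sites

We first deal with the flats that are not very close to a new site.

**Lemma 7.** *Let $x=(b,y)$ and $q\in Z$ satisfy $|x-a_q|\le\operatorname{dist}(x,P_0)$. Then $b\in\Delta$. Moreover, for $\Lambda=(n_A,n_{A'})$ with $A,A'\in\mathcal A\cup\mathcal B$, there is $\theta\in[0,\Theta]$ such that*
$$|\Lambda(a_q)-\theta\Lambda(x)|\le C\big(\delta^{1/3}r+\delta^7|\Lambda(a_q)|\big). \tag{4.9}$$

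*Proof.* *Step 1: the estimate, assuming $b\in\Delta$.* Write $\mu=\mu_*(b)$, and let $v$ be the $F^\perp$-component of $a_q-p$. Lemma 6 for the path from $p$ to $q$, with $D=r$, and (4.4) give
$$|x-a_q|^2-|x-p|^2=\mu|v|^2-2(y-\mu y_p)\cdot v+O(K\delta\mu r^2).$$

Let $e:=\rho\nabla\mu_*$, a unit normal to $B$ in $F$. Define $\hat p:=(se,y_p+v)$, where $s=O(r^2/\rho)$ solves
$$(\rho+s)^2+|y_p+v|^2=\rho^2+|y_p|^2.$$
Then $\hat p$ and $p$ have the same projection onto $B$ and the same distance $\varrho\in[\rho,2\rho]$ from it. Also $|\hat p-a_q|\le K\delta^3r$. Since $n_B(x)=(\mu\rho e,y)$,
$$|x-\hat p|^2-|x-p|^2=-2\mu\rho s-2y\cdot v=\mu|v|^2-2(y-\mu y_p)\cdot v+\mu s^2 .$$
Comparing the two expressions, we find
$$|x-\hat p|^2\le\operatorname{dist}(x,P_0)^2+K\delta\mu r^2 .$$
This implies (3.2) with $\sigma=\delta^{10/3}$, because $\sigma^2\varrho|n_B(x)|\ge\delta^{2/3}\mu r^2$. Lemma 3, with $\eta=\delta^7$, gives (4.9).

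*Step 2: proof that $b\in\Delta$.* Suppose for the moment that $b\in\Delta$. Let $\ell\in\mathcal L$ be nonconstant. Its zero set $B'$ belongs to $\mathcal B$ and has distance $\lambda\ge\delta^2\rho/4$ from the origin, so $r\le4\delta\lambda$. Apply (4.9) with $A=A'=B'$, and take the component normal to $B'$ in $F$. We obtain
$$\theta\lambda\frac{\ell(b)}{\ell(0)}\ge\lambda-Cr-C\delta^7\lambda\ge\frac\lambda2 .$$
Thus, under the hypothesis of the lemma, $\min_{\ell\in\mathcal L}\ell(b)/\ell(0)$ never lies in $[1/(4\Theta),1/(2\Theta))$.

The points satisfying that hypothesis form a convex set containing $a_q$. The minimum is continuous on this set and is at least $1-4\delta$ at $a_q$. It is therefore at least $1/(2\Theta)$ throughout. ∎

**Lemma 8.** *If $a_q$ is a point of $P_0\cup S_p$ nearest to $x$, then $a_q$ is $(C\varepsilon,12\Theta)$-admissible for $x$ with respect to $\mathcal A$.*

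*Proof.* Write $x=(b,y)$. By Lemma 7, $b\in\Delta$. Let $\Lambda=(n_A,n_{A'})$ with $A,A'\in\mathcal A$. If $|\Lambda(a_q)|\ge r_0$, the assertion follows from (4.9).

Suppose that $|\Lambda(a_q)|<r_0$. Then $A$ contains a point whose $F$-component has norm at most $2r<\rho$. By the definitions of $\mathcal L_F^1$ and $\rho$, the flat $A$ is a graph. From (4.1) and (4.8), we get $|y_A-y_q|\le2r_0$. Hence $y_A$ is a centre by (4.2). The same holds for $A'$.

Put $D:=\max\{|y_q-y_A|,|y_q-y_{A'}|\}\le2r_0$. If $D=0$, then $\Lambda(a_q)=0$ and we take $\theta=0$. Let $D>0$. Since $|y_q|\le R_*+2r_0$, every point of the net of Lemma 4 within $3D$ of $y_q$ was retained in $Z$.

Let $E$ consist of the points of $Z$ within $3|Z|D$ of $y_q$, and set
$$\mu:=\mu_E(b),\qquad\hat y:=y_q+(y-y_q(b))/\mu .$$
If $|y_{q'}-y_q|\le3D$, the tree path from $q$ to $q'$ lies in $E$. By (4.3), Lemma 6 applies. Together with (4.8) and $|x-a_{q'}|\ge|x-a_q|$, it gives
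$$|\hat y-y_{q'}|^2\ge|\hat y-y_q|^2-K\delta D\,(D+|\hat y-y_q|).$$
Lemma 4(b) now provides one $\theta\in[0,3]$ such that
$$|y_q-y_A-\theta(\hat y-y_A)|\le C\varepsilon D,$$
and likewise for $A'$.

By (4.3), $y-y_A(b)=\mu(\hat y-y_A)+O(K\delta\mu D)$. Let $a_A\in A$ be the site on the track of $y_A$. Using (4.8), we obtain
$$\Big|a_q-a_A-\frac\theta\mu\big(x-x_A(b)\big)\Big|\le C\varepsilon D .$$
Project onto $A^\perp$, and do the same for $A'$. This gives
$$|\Lambda(a_q)-(\theta/\mu)\Lambda(x)|\le C\varepsilon D.$$
Finally, $\theta/\mu\le12\Theta$, and $|\Lambda(a_q)|\ge D/2$ by (4.8) and Lemma 5(1). ∎

**Theorem 1.** *Let $0\le j\le d-1$ and $0<\varepsilon<1$. Every family of $N\ge1$ flats of dimension $j$ in $\mathbb R^d$ has an $(\varepsilon,3\cdot12^j)$-adapted set of at most $C(N/\varepsilon)^C$ points.*

*Proof.* It suffices to obtain accuracy $C\varepsilon$ for small $\varepsilon$. The case $j=0$ follows from Lemma 4, since a nearest point satisfies (3.5).

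For $j\ge1$, the induction hypothesis supplies the set $P_0$ of Section 4.1. Its size is polynomial in $|\mathcal B|/\delta^7$, and hence in $N/\varepsilon$. Let
$$P:=\bigcup_{p\in P_0}S_p .$$
Then $P\supset P_0$ and $|P|\le K|P_0|$. A point of $P$ nearest to $x$ belongs to some $S_p$ and is also nearest to $x$ in $P_0\cup S_p$. It is admissible by Section 4.2 if $|y_p|\ge r_0$, and by Lemma 8 otherwise. ∎

## 5 Conforming Delaunay Meshes and Error Estimates

### 5.1 Meshes of Polynomial Size

Let $S_1,\dots,S_n$ be closed simplices of any dimensions in $\mathbb R^d$. They may intersect arbitrarily. A mesh *conforms* to them if each $S_i$ is a union of its simplices. This includes polyhedral domains with internal interfaces, cracks, edges and points.

**Theorem 2.** *There is a set $P$ of at most $Cn^C$ points such that every Delaunay mesh of $P$ conforms to $S_1,\dots,S_n$ and has at most $Cn^C$ simplices. Every mesh simplex $T\subset S_i$ with $\dim T=\dim S_i$ has the Gabriel property and has its circumcentre in $S_i$. The constant $C$ depends only on $d$.*

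*Proof.* Each $S_i$ is described by $d+1$ affine equations and inequalities. Let $\mathcal H$ consist of the corresponding hyperplanes. Then each $S_i$ is a union of closures of bounded faces of $\mathcal H$. Theorem 1, with $j=d-1$ and $\varepsilon=1/2$, gives a set $P$ of polynomial size protecting $\mathcal H$. Apply Lemma 1. A mesh on $P$ has at most $C|P|^{d+1}$ simplices. ∎

The mesh size can be prescribed without raising the usual power of $h$.

**Theorem 3.** *Let $h>0$, and let $N_h$ be the least number of balls of radius $h$ covering $\bigcup_iS_i$. There is a locally finite set $P$ that protects $\mathcal H$ and satisfies $\operatorname{dist}(\cdot,P)\le h$. Every Delaunay mesh of $P$ has the conformity, Gabriel and circumcentre properties of Theorem 2. All its circumradii are at most $h$, and at most $Cn^CN_h$ of its simplices meet $\bigcup_iS_i$.*

*Proof.* For each $g\in(h/\sqrt d)\mathbb Z^d$, take a set $P_g$ of at most $Cn^C$ points protecting $\mathcal H$ and the $d$ coordinate hyperplanes through $g$. Then $g\in P_g$. Let $Q_g$ consist of the points joined to $g$ by a chain in $P_g$ with steps of length at most $2h$. Put $P:=\bigcup_gQ_g$.

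Since $P$ contains the lattice, $\operatorname{dist}(\cdot,P)\le h$. This also bounds the circumradii. Each $Q_g$ lies within $Cn^Ch$ of $g$, so every ball of radius $3h$ contains at most $Cn^C$ sites. This gives the number of simplices.

Let $x\in H\in\mathcal H$ and $q\in\mathcal N_P(x)\cap Q_g$. Every point of $P_g$ at least as close to $x$ as $q$ is within $2h$ of $q$, and so belongs to $Q_g$. Hence $q\in\mathcal N_{P_g}(x)\subset H$. Thus $P$ protects $\mathcal H$, and Lemma 1 applies. ∎

*Remark 1.* Any mesh of $\bigcup_iS_i$ with circumradii at most $h$ has at least $N_h$ simplices. Theorem 3 is therefore optimal up to the factor $Cn^C$, for all geometries and all $h$.

### 5.2 Error Estimate

Let $\Omega$ be a bounded open set such that $\overline\Omega$ and $\partial\Omega$ are unions of some of the $S_i$. Let $\alpha>0$ be constant on each $d$-dimensional face of $\mathcal H$ in $\Omega$. Suppose that $u\in C(\overline\Omega)$ is a weak solution of
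$$-\operatorname{div}(\alpha\nabla u)=f,\qquad f\in L^\infty(\Omega).$$
Assume that $u$ is $C^2$ on the closure of each such face, with $\|D^2u\|\le M$ there.

Take $P$ from Theorem 3. By Lemma 1(1), $V_p\subset\Omega$ for $p\in P\cap\Omega$. For a facet $\sigma_{pq}=V_p\cap V_q$ of such a cell, set
$$\tau_{pq}:=|p-q|^{-1}\int_{\sigma_{pq}}\alpha\,ds .$$
The Voronoi finite volume scheme is
$$\sum_q\tau_{pq}(u_p-u_q)=\int_{V_p}f\,dx\quad(p\in P\cap\Omega),\qquad u_p=u(p)\quad(p\in P\cap\partial\Omega).$$
The weights are positive and every interior site is connected to a boundary site. Hence the scheme is uniquely solvable and satisfies the discrete maximum principle. The standard consistency argument [9] gives the following estimate.

**Corollary 1.** *The scheme has at most $Cn^CN_h$ unknowns, and $e_p:=u(p)-u_p$ satisfies*
$$\Big(\sum_{\{p,q\}}\tau_{pq}(e_p-e_q)^2\Big)^{1/2}\le hM\Big(d\int_\Omega\alpha\,dx\Big)^{1/2}.$$

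*Proof.* No $H\in\mathcal H$ contains $\sigma_{pq}$, since $H$ would then both bisect and contain the segment $[p,q]$. Thus almost every $x\in\sigma_{pq}$ lies in a $d$-dimensional face. By Lemma 1(1), the closure of that face contains $p$ and $q$. With $\nu=(q-p)/|q-p|$, it follows that
$$\Big|\partial_\nu u(x)-\frac{u(q)-u(p)}{|q-p|}\Big|\le hM .$$
Integrate the equation over $V_p$, subtract the scheme, multiply by $e_p$, and sum. We obtain
$$\sum_{\{p,q\}}\tau_{pq}(e_p-e_q)^2\le hM\sum_{\{p,q\}}\tau_{pq}|p-q|\,|e_p-e_q| .$$
The coefficient $\alpha$ is constant on the open segments from $x$ to $p$ and to $q$. Hence $\tau_{pq}|p-q|^2$ is $d$ times the integral of $\alpha$ over the two pyramids with base $\sigma_{pq}$ and apexes $p,q$. These pyramids lie in $\overline\Omega$ and have disjoint interiors. The Cauchy–Schwarz inequality completes the proof. ∎

*Remark 2.* For $d=2$, Theorem 3 gives $H_T\le Ch$ for the parameter of [11]. For $d\ge3$ we claim no angle bound, and slivers may occur; Corollary 1 does not need to exclude them. The exponent produced by the induction is large, and we have not determined the optimal one.
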